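\documentclass[12pt,a4paper,reqno]{amsart}

\usepackage{amsmath,amssymb,amscd}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
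\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\db}{\bar\partial}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\odd}{\mathrm{odd}}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Fred}{Fred}

\begin{document}

\title[The space of commuting Fredholm tuples]{The homotopy type of the space of commuting Fredholm tuples}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the homotopy type of the space of commuting $n$-tuples of Hilbert space operators that are Fredholm in the sense of Taylor. The invertible tuples form a weakly contractible space, and the Fredholm tuples form a classifying space for $K$-theory. In particular, two commuting Fredholm tuples can be joined by a path of such tuples exactly when they have the same index. No condition is imposed on the adjoints. More generally, the tuples whose essential spectrum avoids a Stein compact set $Z$ are classified up to deformation by $K^0(Z)$. For at most three operators, the index and the holomorphic determinant line bundle form a complete set of invariants. The proof presents a family of tuples as the cohomology of a complex built from Dolbeault modules and the dual of a Bergman space.
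\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The index and the determinant line are the two basic invariants of a Fredholm complex. J. Kaad and R. Nest proved that the determinant lines form a holomorphic line bundle, and that the torsion isomorphisms between them are holomorphic, \cite{KN19}. Their purpose was to carry the work of R. Carey and J. Pincus over to several commuting operators, where the relevant complex is the Koszul complex, see \cite{KN18}.

For a single operator one knows exactly how much these invariants see. The invertible operators form a contractible space, \cite{Kui}, and the Fredholm operators form a classifying space for $K$-theory, \cite{Ati,Jan}. Thus the index labels the components, and the determinant line bundle generates the second cohomology group of each of them. In this paper we prove the corresponding theorems for commuting tuples. The obstacle is that commutativity is a rigid condition. It is in general destroyed by polar decompositions, by convex combinations, and by small or compact perturbations.
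\medskip

Fix $n \geq 1$ and a separable infinite dimensional Hilbert space $H$. A commuting tuple $A = (A_1,\ldots,A_n) \in \cL(H)^n$ is \emph{invertible} when its Koszul complex is exact, and \emph{Fredholm} when this complex has finite dimensional cohomology, \cite{Tay,Cur}. The Taylor spectrum $\sigma(A)$ consists of the $\lambda \in \cc^n$ for which $A - \lambda$ is not invertible. The essential spectrum $\sigma_e(A)$ consists of those for which $A-\lambda$ is not Fredholm. For a non-empty compact set $Z \subseteq \cc^n$, consider the spaces of commuting tuples
\[
\cG_Z := \{ A \mid \sigma(A) \cap Z = \emptyset \} \quad \text{and} \quad
\cF_Z := \{ A \mid \sigma_e(A) \cap Z = \emptyset \}
\]
with the topology of the operator norm. For $Z = \{0\}$ these are the invertible tuples and the Fredholm tuples.

Our first result extends Kuiper's theorem.

\begin{thmA}[{\bf Contractibility}]
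If $\cc^n \setminus Z$ is connected, then $\cG_Z$ is weakly contractible.
\end{thmA}

The sum of the Koszul differential of $A - \lambda$ and its adjoint gives an operator $D(A - \lambda)$ from the even to the odd cochains. It is Fredholm when $A \in \cF_Z$ and $\lambda \in Z$. We therefore have a continuous map and an associated family index,
\[
D : \cF_Z \to C(Z,\Fred) \quad \text{and} \quad \Ind : [X,\cF_Z] \to K^0(X \times Z),
\]
where $\Fred$ is the space of Fredholm operators and $X$ is compact.

The set $Z$ is \emph{Stein} when it has a basis of pseudoconvex open neighborhoods. Examples are the polynomially convex compact sets, in particular all compact subsets of $\rr^n$, and the torus $\TT^n$. Our main result is the following.

\begin{thmB}[{\bf Classification}]
Let $Z \subseteq \cc^n$ be a Stein compact set with connected complement. Then
\[
\Ind : [X,\cF_Z] \to K^0(X \times Z)
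\]
is a bijection for every finite simplicial complex $X$, and $D : \cF_Z \to C(Z,\Fred)$ is a weak homotopy equivalence. In particular, $\pi_k(\cF_Z) \cong K^{-k}(Z)$ for all $k \geq 0$.
\end{thmB}

The case of a point solves the deformation problem for commuting tuples.

\begin{thmC}[{\bf Deformation of Fredholm tuples}]
Two commuting Fredholm $n$-tuples on $H$ can be joined by a norm continuous path of commuting Fredholm $n$-tuples if and only if they have the same index. The space of all such tuples is weakly equivalent to $\zz \times BU$.
\end{thmC}

For a general set $Z$ the index is no longer the only invariant. Let $\det(A)$ denote the holomorphic determinant line bundle of the Koszul complexes of $A - \lambda$. It is defined on $\cc^n \setminus \sigma_e(A)$.

\begin{thmD}[{\bf Completeness of the determinant line bundle}]
Let $n \leq 3$ and let $Z$ be as in Theorem B. Two tuples $A,A' \in \cF_Z$ lie in the same path component if and only if $A - \lambda$ and $A' - \lambda$ have the same index for all $\lambda \in Z$ and the line bundles $\det(A)$ and $\det(A')$ are holomorphically isomorphic near $Z$. Every locally constant function $Z \to \zz$ occurs together with every holomorphic line bundle near $Z$.
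\end{thmD}

The Stein condition cannot be removed from Theorem B, and the obstruction comes from the holomorphic structure of $\det(A)$, see Example \ref{e:nonstein}.
\medskip

The deformation problem, which asks whether the index labels the path components, goes back to R. Curto, \cite{Cur}. He worked with almost doubly commuting tuples, where $A_i$ commutes modulo compact operators with $A_j$ and $A_j^*$ for $i \neq j$. He solved the problem for pairs with a semi-Fredholm coordinate. The path components of that class are the subject of the recent paper \cite{LLW}. Commuting tuples need not satisfy any relation involving adjoints, and we know of no earlier proof even of the connectedness of the invertible commuting pairs. The reduction to the invertible case by a compact perturbation, which works for one operator, is not available: R. Gelca found commuting pairs of index zero which have no invertible commuting compact perturbation, \cite{Gel}.

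For essentially normal tuples, $K$-homology gives a classification modulo compact operators, \cite{BDF}. Invariants of the same kind have been attached to arbitrary commuting tuples, see \cite{Lev} and \cite{EP}, and G. Segal showed that Fredholm complexes represent $K$-theory, \cite{Seg}. Theorem B says that over a Stein compact set these invariants are complete up to deformation, and that all their values are attained. We do not treat tuples which commute only modulo compact operators.

The proof has two parts. First, we present a family of tuples as the cohomology of a complex of modules of two standard kinds. The first kind has a smooth functional calculus and can be deformed to a scalar tuple. The second kind is the dual of a Bergman space, twisted by a holomorphic vector bundle. Since extensions of modules split after a deformation, this classifies families up to the addition of a scalar tuple. The Koszul--Dolbeault complex used here is that of Taylor's functional calculus and M. Putinar's sheaf model, see \cite{EP}. Second, we show that every family absorbs a scalar tuple. This rests on Voiculescu's theorem, \cite{Voi}, in the continuous form found by M. Dadarlat and S. Eilers, \cite{DE}.
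\medskip

\noindent The sections are arranged as follows.
\medskip

\noindent Section \ref{s:fam} introduces a monoid of stable homotopy classes of families and shows that classes are additive in extensions.
\medskip

\noindent Section \ref{s:dol} describes the Dolbeault modules and the dual Bergman module.
\medskip

\noindent Section \ref{s:red} replaces the Koszul complex by a finite complex of holomorphic vector bundles near $Z$.
\medskip

\noindent Section \ref{s:pres} computes the stable class of a family in terms of this finite complex.
\medskip

\noindent Section \ref{s:abs} proves that stable homotopy and homotopy coincide.
\medskip

\noindent Section \ref{s:class} contains the proofs of Theorems A, B and C, and Section \ref{s:det} treats the determinant line bundle.

\section{Families of Hilbert modules}\label{s:fam}
\emph{From now on, $Z \subseteq \cc^n$ is a non-empty compact set with connected complement and $X$ is a finite simplicial complex.}

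\subsection{Koszul complexes}
A \emph{module} is a separable Hilbert space, possibly of finite dimension, together with a commuting $n$-tuple of bounded operators. We use the same letter for the module and the tuple. Module maps are bounded. All complexes are cochain complexes with finitely many non-zero terms. Exactness and quasi-isomorphisms are meant in the algebraic sense.

The Koszul complex $\Kos(A)$ has the space $A \otimes \Lambda^k\cc^n$ in degree $-k$. Its differential is $d = \sum_i A_i \otimes \iota_i$, where $\iota_i$ is contraction with the $i$-th coordinate. We use the following standard facts, see \cite{Tay,Cur,Seg}.
\begin{enumerate}
\item A complex of Hilbert spaces is exact, respectively Fredholm, if and only if $d + d^*$ is invertible, respectively Fredholm. Both conditions are therefore open.
\item A short exact sequence of modules gives a long exact sequence of Koszul cohomology groups.
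\item The $K$-theory index of a continuous family of Fredholm complexes over a compact space is invariant under continuous chain maps which are fiberwise quasi-isomorphisms. For a complex of vector bundles it is the alternating sum of the terms.
\end{enumerate}

\subsection{Stable homotopy classes}
A \emph{Hilbert bundle} over $X$ is the range of a norm continuous family of orthogonal projections on a separable Hilbert space. Morphisms are norm continuous. Quotients by subbundles are identified with orthogonal complements. A \emph{family} is a Hilbert bundle with $n$ commuting endomorphisms.

A family $A$ is \emph{$Z$-Fredholm} when $A_x - \lambda$ is Fredholm for all $(x,\lambda) \in X \times Z$. We define \emph{$Z$-invertible} families in the same way. The arguments in this section apply to both notions, so we choose one of them and call the corresponding families \emph{admissible}.

By Kuiper's theorem, a Hilbert bundle with infinite dimensional fibers is trivial, and any two trivializations are homotopic. An admissible family with infinite dimensional fibers therefore determines a homotopy class of maps from $X$ to $\cF_Z$, or to $\cG_Z$. We write $A \simeq A'$ when two families determine the same class. This holds for isomorphic families, even if the isomorphism is not unitary, and for the two ends of an admissible family over $X \times [0,1]$.

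Fix a point $\tau \notin Z$, and let $T$ denote the scalar tuple $\tau$ acting on $\ell^2$.

\begin{dfn}
Two admissible families $A$ and $A'$ are \emph{stably homotopic} when $A \oplus T \simeq A' \oplus T$. The class of $A$ is denoted by $[A]$. The classes form a commutative monoid under direct sum. It is denoted by $M(X)$ for $Z$-Fredholm families and by $M_0(X)$ for $Z$-invertible families.
\end{dfn}

A constant family given by a scalar tuple $c \notin Z$ has class zero, because $c$ can be joined to $\tau$ in $\cc^n \setminus Z$.

\begin{lemma}\label{l:ext}
Let $0 \to A' \to A \to A'' \to 0$ be a fiberwise exact sequence of families. If two of them are admissible, then so is the third. In that case $A$ can be deformed through admissible families to a family isomorphic to $A' \oplus A''$. In particular, $[A] = [A'] + [A'']$.
\end{lemma}
\begin{proof}
The first claim follows from the long exact sequence. Up to isomorphism, $A$ is the value at $t = 1$ of
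\[
A_i(t) = \begin{pmatrix} A_i' & t C_i \\ 0 & A_i'' \end{pmatrix}, \qquad t \in [0,1].
\]
The off-diagonal entry of $[A_i(t),A_j(t)]$ is linear in $t$, so $A(t)$ is a commuting tuple for all $t$. It is an extension of $A''$ by $A'$, and hence admissible.
\end{proof}

\begin{lemma}\label{l:complex}
Let $A$ be a family, regarded as a complex in degree zero. Suppose that there are complexes of families and fiberwise quasi-isomorphisms
\[
A \longleftarrow \cP \longrightarrow \cC,
\]
where $\cP^j = 0$ for $j > 0$ and every $\cC^j$ is admissible. Then $A$ is admissible and
\[
[A] + [\cC^{\odd}] = [\cC^{\ev}].
\]
\end{lemma}
\begin{proof}
Let $N^j$ and $I^j$ be the cocycles and coboundaries in $\cC^j$. They agree for $j \neq 0$. The surjection $\cP^0 \to A$ has a continuous linear section. Composing it with $\cP^0 \to \cC^0$ gives a map $\psi$, and on each fiber
\[
(d,\psi) : (\cC^{-1}/N^{-1}) \oplus A \to N^0
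\]
is a bounded bijection. Hence $I^0$ is closed, so all the differentials of $\cC$ have closed range.

It follows that the Laplacian $\Delta = dd^* + d^*d$ is invertible on $\cC^j$ for $j \neq 0$. The orthogonal projections onto $I^j$, $I^{j+1}$ and $(N^{j-1})^\perp$ are $dd^*\Delta^{-1}$, $d\Delta^{-1}d^*$ and $d^*\Delta^{-1}d$. They depend continuously on $x$. Thus all the $N^j$ and $I^j$, including those of degree zero, are subfamilies. Moreover, $\psi$ induces an isomorphism of families $A \cong N^0/I^0$.

Now apply Lemma \ref{l:ext} to the sequences $0 \to N^j \to \cC^j \to I^{j+1} \to 0$, starting from both ends of the complex. All the $N^j$ and $I^j$ are then admissible, and so is $A$. We obtain $[\cC^j] = [I^j] + [I^{j+1}]$ for $j \neq 0$ and $[\cC^0] = [I^0] + [A] + [I^1]$. Both sides of the asserted identity are therefore equal to $[A] + \sum_j [I^j]$.
\end{proof}

\subsection{Smooth modules}
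A module is \emph{smooth} when the action of the polynomials extends to a continuous unital action of $C^\infty(\cc^n)$. It is \emph{supported} in a compact set $F$ when every function vanishing near $F$ acts as zero.

The Taylor spectrum is then contained in $F$. Indeed, for $\lambda \notin F$ there are smooth functions $g_i$ with $\sum_i g_i \cdot (z_i - \lambda_i) = 1$ near $F$, and they provide a contraction of the Koszul complex.

\begin{lemma}\label{l:smooth}
Let $A$ be a smooth module supported in a compact set $F$ disjoint from $Z$. Then the constant family $A$ has class zero in $M_0(X)$, and hence also in $M(X)$.
\end{lemma}
\begin{proof}
Choose smooth functions $\chi_1,\ldots,\chi_m$ with sum one near $F$, such that $\chi_k$ is supported in a closed ball $B_k$ disjoint from $Z$. Let $A^{(k)}$ be the closure of $\chi_1 A + \ldots + \chi_k A$. These submodules increase from $A^{(0)} = 0$ to $A^{(m)} = A$. The quotient $A^{(k)}/A^{(k-1)}$ is smooth and supported in $B_k$.

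By Lemma \ref{l:ext} we may thus assume that $\sigma(A)$ lies in a closed ball disjoint from $Z$. Let $c$ be its center. The tuples $c + t(A - c)$, $t \in [0,1]$, have their spectra in the same ball, and they join $A$ to the scalar tuple $c$.
\end{proof}

\section{Dolbeault modules}\label{s:dol}
\emph{In this section $\Omega$ is a bounded open neighborhood of $Z$, and $B$ is an open polydisc with center $0$ and radius $R$ which contains $\overline{\Omega}$.}

The Bergman space of a bounded open set $U$ is denoted by $L^2_a(U)$. Let $\cD^q$ be the space of square integrable $(0,q)$-forms $u$ on $B$ for which $\db u$ is square integrable. We give it the graph norm. Let $\cD_c^q \subseteq \cD^q$ be the closure of the smooth forms with compact support in $\Omega$, and put $\cS^q := \cD^q/\cD^q_c$.

Multiplication by functions turns these spaces into smooth modules, and the norm of a multiplication operator is controlled by the $C^1$-norm of the function. The operator $\db$ commutes with holomorphic functions. We thus have an exact sequence of complexes of modules
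\begin{equation}\label{eq:dol}
0 \to \cD_c \to \cD \to \cS \to 0.
\end{equation}
Let $\cQ := L^2_a(\Omega)'$ be the dual of the Bergman space, with the transposed action of the coordinate functions. We write $\cQ[-n]$ for this module placed in degree $n$.

\begin{lemma}\label{l:dol}
The following holds:
\begin{enumerate}
\item The inclusion $L^2_a(B) \to \cD$ is a quasi-isomorphism.
\item Each $\cS^q$ is supported in $\overline{B} \setminus \Omega$.
\item If $\Omega$ is pseudoconvex, then the pairing $\int_\Omega g\, dz_1 \wedge \ldots \wedge dz_n \wedge u$, where $g \in L^2_a(\Omega)$ and $u \in \cD_c^n$, defines a quasi-isomorphism $\cD_c \to \cQ[-n]$.
\end{enumerate}
\end{lemma}
\begin{proof}
H\"ormander's theorem says that on a bounded pseudoconvex open set the equation $\db u = f$ has an $L^2$-solution for every $\db$-closed $L^2$-form $f$ of type $(p,q)$ with $q \geq 1$, \cite{Hor}. This proves (1).

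An element of $\cD^q$ with compact support in $\Omega$ belongs to $\cD_c^q$, as one sees by mollification. This proves (2).

The transpose of the minimal closed extension of $\db$ on $(0,q)$-forms on $\Omega$ is, up to sign, the maximal extension on $(n,n-q-1)$-forms. By H\"ormander's theorem the maximal complex has closed ranges, and its only cohomology is $L^2_a(\Omega)$, in degree zero. The minimal complex therefore has closed ranges and the dual cohomology. This proves (3); compare \cite{CS}.
\end{proof}

Let $A : X \to \cL(H)^n$ be a continuous family of commuting tuples, and let $E$ be a module with tuple $z$. We write
\[
A \boxtimes E := \Kos(A \otimes 1 - 1 \otimes z)
\]
for the Koszul complex on the Hilbert tensor product $H \otimes E$. We regard it as a complex of families \emph{by means of the tuple $1 \otimes z$}. Its terms are then constant families, and only the differential depends on $x$.

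For a complex of modules $E$, we let $A \boxtimes E$ be the total complex. An exact complex of Hilbert spaces splits, so it remains exact after tensoring with $H$. Consequently, $A \boxtimes -$ preserves short exact sequences and quasi-isomorphisms.

\begin{lemma}\label{l:res}
Suppose that $\|A_{x,i}\| < R$ for all $x$ and $i$. Then $h \otimes z^\alpha \mapsto A^\alpha h$ defines a quasi-isomorphism of complexes of families
\[
A \boxtimes L^2_a(B) \to A.
\]
\end{lemma}
\begin{proof}
Suppose first that $n = 1$. The norm of $z^k$ is a constant multiple of $R^k/\sqrt{k+1}$. For $f = \sum_k f_k \otimes z^k$, the series $f(A) := \sum_k A^k f_k$ therefore defines a bounded surjection onto $H$. It intertwines $z$ with $A$ and is norm continuous in $x$. Furthermore,
\[
f - f(A) \otimes 1 = (z - A)g, \qquad g_k := \sum_{m > k} A^{m-k-1} f_m.
\]
The map $f \mapsto g$ is bounded, since it is dominated by convolution with a summable sequence. Finally, if $(z - A)g = 0$, then $g_k = A^m g_{k+m} \to 0$ as $m \to \infty$. So $z - A$ is injective, and its range is the kernel of $f \mapsto f(A)$.

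In general, $L^2_a(B)$ is the tensor product of the Bergman spaces of $n$ discs. Substituting $A_n$ for $z_n$ commutes with $A_i - z_i$ for $i < n$, and the result follows by induction.
\end{proof}

An operator valued function on $X \times U$, where $U \subseteq \cc^n$ is open, will be called \emph{holomorphic} when it is norm continuous and holomorphic in the second variable.

Let $e$ be a holomorphic function with values in the idempotents of $M_N(\cc)$, defined near $X \times \overline{\Omega}$. It acts as a norm continuous family of idempotents on $\cc^N \otimes \cQ$ and commutes with the coordinate functions. Its range is a family, which we denote by $\cQ_e$. The class of the range of $e$ in $K^0(X \times Z)$ is denoted by $[e]$.

\begin{lemma}\label{l:index}
Suppose that $\Omega$ is pseudoconvex. Then $\cQ_e$ is $Z$-Fredholm and $\Ind(\cQ_e) = (-1)^n[e]$.
\end{lemma}
\begin{proof}
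Let $\lambda \in \Omega$, and apply the Koszul complex of $z - \lambda$ to
\[
\cQ[-n] \longleftarrow \cD_c \longrightarrow \cD \longleftarrow L^2_a(B).
\]
All three maps become quasi-isomorphisms by Lemma \ref{l:dol}; for the middle one we use that $\lambda \notin \sigma(\cS^q)$. By Lemma \ref{l:res}, applied to the scalar tuple $\lambda$, the cohomology on the right is $\cc$ in degree zero.

Hence $\Kos(\cQ - \lambda)$ has one-dimensional cohomology, concentrated in degree $-n$. It is spanned by the evaluation functional $\delta_\lambda \in \cQ$. This vector depends continuously on $\lambda$, and a holomorphic function $g$ acts on it as multiplication by $g(\lambda)$. The cohomology of $\Kos((\cQ_e)_x - \lambda)$ is thus the space $e(x,\lambda)\cc^N \otimes \delta_\lambda$, placed in degree $-n$. The inclusion of this vector bundle is a fiberwise quasi-isomorphism, which proves the lemma.
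\end{proof}

\section{Finite dimensional reductions}\label{s:red}
\emph{In this section $Z$ is Stein.}

\begin{dfn}
Let $A : X \to \cF_Z$ be continuous, and let $U$ be an open neighborhood of $Z$. A \emph{reduction} of $A$ over $U$ consists of
\begin{enumerate}
\item a complex $V$ over $X \times U$ with holomorphic differentials, where each term $V^j$ is the range of a holomorphic idempotent matrix $e_j$;
\item a holomorphic chain map $\Kos(A_x - \lambda) \to V_{x,\lambda}$ which is a quasi-isomorphism for every $(x,\lambda) \in X \times U$.
\end{enumerate}
\end{dfn}

For any reduction we have
\begin{equation}\label{eq:indred}
\Ind(A) = \sum_j (-1)^j [e_j].
\end{equation}

The construction of a reduction is a global version of the construction of local trivializations in \cite[Section 7]{KN19}. It uses the following theorem of G. Allan, \cite{All}: if a holomorphic function from a pseudoconvex open set to a unital Banach algebra is right invertible at every point, then it has a holomorphic right inverse.

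\begin{lemma}\label{l:kernel}
Let $E$ and $F$ be separable Hilbert spaces. Let $f$ and $\pi$ be holomorphic near $X \times Z$, with values in $\cL(E,F)$ and in the idempotents of $\cL(F)$. Suppose that $\pi f = f$, and that $f$ and $\pi$ have the same range at every point of $X \times Z$. Then the ranges agree near $X \times Z$, and there the kernel of $f$ is the range of a holomorphic idempotent.
\end{lemma}
\begin{proof}
The map $(f, 1 - \pi) : E \oplus F \to F$ is surjective on $X \times Z$, and hence on $X \times U$ for some pseudoconvex neighborhood $U$ of $Z$. After adding the identity of $\ell^2$, we may regard it as a holomorphic function $g : U \to C(X,\cL(\ell^2))$. It has the pointwise right inverse $g^*(gg^*)^{-1}$.

Allan's theorem now gives holomorphic functions $s$ and $s'$ with $fs + (1 - \pi)s' = 1$. Thus $fs = \pi$, and $1 - sf$ is an idempotent onto the kernel of $f$.
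\end{proof}

\begin{prop}\label{p:red}
Every continuous map $A : X \to \cF_Z$ has a reduction over some neighborhood of $Z$.
\end{prop}
\begin{proof}
Let $C$ be the transpose of the complex $\Kos(A_x - \lambda)$. It is holomorphic, and Fredholm on $X \times Z$. We construct a complex $V$ and a holomorphic chain map $V \to C$ with exact mapping cone. The transpose of this map is then a reduction. Neighborhoods of $Z$ will be shrunk finitely many times.

We use descending induction on $j$, starting from the top degree of $C$ with $V = 0$. Suppose that the finite dimensional spaces $V^k$ and the maps out of them are defined for $k > j$. Suppose also that the cone, with terms $C^k \oplus V^{k+1}$, is exact in degrees $k > j$, and that its cocycles of degree $j$ form the range of a holomorphic idempotent $\pi$.

At each point of $X \times Z$, the image of $C^{j-1}$ has finite codimension in the range of $\pi$. By compactness and the openness of surjectivity, there are fixed vectors $v_1,\ldots,v_N \in C^j \oplus V^{j+1}$ such that
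\[
C^{j-1} \oplus \cc^N \to C^j \oplus V^{j+1}, \qquad (c,t) \mapsto (dc,0) + \pi \sum_i t_i v_i
\]
has the same range as $\pi$ at every point of $X \times Z$. Put $V^j := \cc^N$. The two components of $t \mapsto \pi\sum_i t_iv_i$ define the chain map and, up to sign, the differential on $V^j$. Lemma \ref{l:kernel} completes the induction step.

When $j$ is one less than the lowest degree of $C$, the idempotent $\pi$ acts on the finite dimensional space $V^{j+1}$. We then let $V^j$ be its range and stop.
\end{proof}

We shall also need the Oka principle in the following form.

\begin{prop}\label{p:oka}
Every element of $K^0(X \times Z)$ is of the form $[e] - [e']$ for holomorphic idempotent matrices $e$ and $e'$ near $X \times Z$. If $[e] = [e']$, then for some $k$ the idempotents $e \oplus 1_k$ and $e' \oplus 1_k$, enlarged by suitable zero blocks, are homotopic through holomorphic idempotents near $X \times Z$.
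\end{prop}
\begin{proof}
Both claims hold for continuous idempotents on $X \times Z$. The idempotents in $M_N(\cc)$ form a manifold $Y$. Maps into $Y$, and homotopies between given maps, therefore extend from $X \times Z$ to $X \times U$ for some pseudoconvex neighborhood $U$ of $Z$.

Each component of $Y$ is a complex homogeneous space. By Grauert's Oka principle, the inclusion of the holomorphic maps $U \to Y$ in the continuous ones is a weak homotopy equivalence, see \cite{Gra} and \cite[Chapter 5]{For}. It therefore induces a bijection on homotopy classes of maps from $X$.
\end{proof}

\section{The stable class of a family}\label{s:pres}
\emph{In this section $A : X \to \cF_Z$ is a continuous map.}

We can now prove the identity on which the classification rests.

\begin{thm}\label{t:stable}
The following holds:
\begin{enumerate}
\item If $A$ takes values in $\cG_Z$, then $[A] = 0$ in $M_0(X)$.
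\item Suppose that $Z$ is Stein and that $V$ is a reduction of $A$ over $U$, with idempotents $e_j$. Let $\Omega$ be any bounded pseudoconvex neighborhood of $Z$ with $\overline{\Omega} \subseteq U$, and let $\cQ = L^2_a(\Omega)'$. Then, in $M(X)$,
\[
[A] + \sum_{j + n \ \mathrm{odd}} [\cQ_{e_j}] = \sum_{j + n \ \mathrm{even}} [\cQ_{e_j}].
\]
\end{enumerate}
\end{thm}
\begin{proof}
We treat both cases together. In case (1), let $V := 0$, and let $\Omega$ be a bounded open neighborhood of $Z$ such that $A_x - \lambda$ is invertible near $X \times \overline{\Omega}$. Pseudoconvexity will not be needed in that case. Choose the polydisc $B \supseteq \overline{\Omega}$ so large that Lemma \ref{l:res} applies.

Let $V \boxtimes \cD_c$ be the total complex with terms $e_j(\cc^{N_j} \otimes \cD_c^q)$, where $N_j$ is the size of $e_j$. Its differential is formed from $\db$ and multiplication by the differential of $V$. Multiplication by the holomorphic chain map of the reduction gives a map of complexes of families
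\begin{equation}\label{eq:first}
A \boxtimes \cD_c \to V \boxtimes \cD_c.
\end{equation}
Continuity in $x$ follows from the Cauchy estimates.

We claim that \eqref{eq:first} is a quasi-isomorphism. Fix $x$. The cone of $\Kos(A_x - \lambda) \to V_{x,\lambda}$ is exact for all $\lambda$ near $\overline{\Omega}$. It thus has the contraction $d^*(dd^* + d^*d)^{-1}$, which is a smooth function of $\lambda$. Smooth operator valued functions act on vector valued forms in $\cD_c^q$. The cone of \eqref{eq:first} is therefore the total complex of a finite double complex which is exact for each fixed $q$. This proves the claim.

Let $\cV$ be the complex with $\cV^{j+n} := \cQ_{e_j}$ and differential induced from $V$. By Lemma \ref{l:dol}(3), the map $V \boxtimes \cD_c \to \cV$ is a quasi-isomorphism on each of the direct summands cut out by the $e_j$. It is therefore a quasi-isomorphism. Composing with \eqref{eq:first}, we obtain a quasi-isomorphism
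\[
\phi : A \boxtimes \cD_c \to \cV.
\]
In case (1) we have $\cV = 0$, and this just says that $A \boxtimes \cD_c$ is exact.

Form the pushout
\[
\cC := \big( (A \boxtimes \cD) \oplus \cV \big) \big/ \{ (\xi,-\phi\xi) \mid \xi \in A \boxtimes \cD_c \}.
\]
The subspace in the denominator is the range of a morphism which is bounded below, so $\cC$ is a complex of families. By \eqref{eq:dol} we have a commutative diagram with exact rows,
\[
\begin{CD}
0 @>>> A \boxtimes \cD_c @>>> A \boxtimes \cD @>>> A \boxtimes \cS @>>> 0 \\
@. @V{\phi}VV @VVV @| @. \\
0 @>>> \cV @>>> \cC @>>> A \boxtimes \cS @>>> 0
\end{CD}
\]
The middle vertical map is a quasi-isomorphism by the five lemma. Together with Lemma \ref{l:dol}(1) and Lemma \ref{l:res}, this gives quasi-isomorphisms
\[
A \longleftarrow A \boxtimes L^2_a(B) \longrightarrow \cC.
\]

Each term of $A \boxtimes \cS$ is a constant family given by a smooth module supported in $\overline{B} \setminus \Omega$. It has class zero by Lemma \ref{l:smooth}. Each term of $\cV$ is admissible by Lemma \ref{l:index}. Lemma \ref{l:ext}, applied to the lower row, shows that $\cC^j$ is admissible and that $[\cC^j] = [\cV^j]$. The theorem now follows from Lemma \ref{l:complex}.
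\end{proof}

\section{Absorption of scalar tuples}\label{s:abs}
\emph{In this section $A$ is a continuous map from $X$ to $\cF_Z$, or to $\cG_Z$, and homotopies are taken in the same space.}

Our aim is to remove the summand $T$ from the definition of stable homotopy.

\begin{thm}\label{t:abs}
We have $A \simeq A \oplus T$.
\end{thm}

Let $\cE \subseteq \cL(H)$ be the separable $C^*$-algebra generated by the identity, the compact operators $\cK$, and all the operators $A_{x,i}$. Let $\rho$ be a unital representation of $\cE$ on a non-zero separable Hilbert space $H_\rho$. Suppose that $\rho$ vanishes on $\cK$ and has infinite multiplicity. Put
\[
E_x := \rho(A_x).
\]
This is a continuous family of commuting tuples. It is $Z$-invertible, because $D(A_x - \lambda)$ is a matrix over $\cE$ which is invertible modulo $\cK$ for $\lambda \in Z$.

\begin{lemma}\label{l:voi}
We have $A \simeq A \oplus E$.
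\end{lemma}
\begin{proof}
The argument follows \cite{DE}. By Voiculescu's theorem, \cite{Voi}, there is an isometry $v : \bigoplus_{k \geq 0} H_\rho \to H$ such that $v \big(\bigoplus_k \rho(a)\big) - av$ is compact for all $a \in \cE$. Its restrictions $v_k$ to the summands have orthogonal ranges, and $\|v_k\rho(a) - av_k\| \to 0$ by compactness. The formula
\[
v_{k + s} := \cos(\pi s/2)\, v_k + \sin(\pi s/2)\, v_{k+1}, \qquad s \in [0,1],
\]
defines a norm continuous path of isometries with $\|v_t \rho(a) - av_t\| \to 0$ as $t \to \infty$. Since $\cE$ is self-adjoint, we also have $\|\rho(a) v_t^* - v_t^* a\| \to 0$.

Choose a unitary $(w_1,w_2) : H_\rho \to H_\rho \oplus H_\rho$ which intertwines $\rho$ with $\rho \oplus \rho$. Then
\[
u_t\xi := \big( (1 - v_tv_t^*)\xi + v_t w_1 v_t^*\xi ,\ w_2 v_t^* \xi \big)
\]
defines a norm continuous path of unitaries $H \to H \oplus H_\rho$. It satisfies $u_t^*(a \oplus \rho(a))u_t \to a$, uniformly for $a$ in any compact subset of $\cE$. The tuples $u_t^*(A_x \oplus E_x)u_t$, completed by $A_x$ at $t = \infty$, form the required homotopy.
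\end{proof}

It remains to find a scalar summand in $E$. Eigenvectors cannot be chosen continuously in $x$, so we only choose them at the vertices.

\begin{lemma}\label{l:summand}
The representation $\rho$ can be chosen such that $E \simeq E' \oplus T$ in $\cG_Z$ for some $Z$-invertible family $E'$.
\end{lemma}
\begin{proof}
Let $x_1,\ldots,x_m$ be the vertices of $X$. Every commuting tuple of Hilbert space operators has a joint approximate eigenvalue, \cite{Bun}. Apply this to the image of $A_{x_j}$ in a faithful representation of $\cE/\cK$. We obtain a point $\lambda^j \in \cc^n$ and a state of $\cE/\cK$ which vanishes on
\[
\sum_i (A_{x_j,i} - \lambda^j_i)^*(A_{x_j,i} - \lambda^j_i).
\]
The cyclic vector of the GNS representation is a joint eigenvector of $A_{x_j}$. Let $\rho$ be the sum of these $m$ representations, each repeated infinitely often.

The tuple $E_{x_j}$ then has an infinite dimensional joint eigenspace $N$ with eigenvalue $\lambda^j$. In particular $\lambda^j \notin Z$. Let $E''$ be the quotient module. Lemma \ref{l:ext} and Theorem \ref{t:stable}(1), applied over a point, give paths in $\cG_Z$,
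\[
E_{x_j} \simeq N \oplus E'' \simeq T \oplus E'' \simeq T.
\]

The closed star of $x_j$ is a contractible subcomplex of $X$. The restriction of $E$ to it is therefore homotopic to the constant scalar tuple $\tau$ on $H_\rho$. By the homotopy extension property, $E$ is homotopic to a map $E^{(j)} : X \to \cG_Z$ which equals $\tau$ on this star. As $\rho$ has infinite multiplicity,
\[
E \cong E^{\oplus m} \simeq E^{(1)} \oplus \ldots \oplus E^{(m)}.
\]

Let $\beta_1,\ldots,\beta_m$ be the barycentric coordinates on $X$. We have $E^{(j)}_x = \tau$ whenever $\beta_j(x) \neq 0$. The isometries
\[
H_\rho \to H_\rho^{\oplus m}, \qquad \xi \mapsto \big( \sqrt{\beta_1(x)}\,\xi, \ldots, \sqrt{\beta_m(x)}\,\xi \big)
\]
depend continuously on $x$. Their ranges reduce $\bigoplus_j E^{(j)}_x$, which acts on them as the scalar tuple $\tau$. We let $E'$ be the orthogonal complement.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:abs}]
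The two lemmas give $A \simeq A \oplus E' \oplus T$. Since $T \cong T \oplus T$, it follows that $A \oplus T \simeq A \oplus E' \oplus T \simeq A$.
\end{proof}

\section{Proofs of the classification theorems}\label{s:class}
By Theorem \ref{t:abs}, the natural maps
\begin{equation}\label{eq:unstable}
[X,\cG_Z] \to M_0(X) \quad \text{and} \quad [X,\cF_Z] \to M(X)
\end{equation}
are bijections.

\begin{proof}[Proof of Theorem A]
By Theorem \ref{t:stable}(1) and \eqref{eq:unstable}, the set $[X,\cG_Z]$ has exactly one element for every finite simplicial complex $X$.
\end{proof}

\emph{For the rest of this section $Z$ is Stein.}

\begin{lemma}\label{l:group}
The monoid $M(X)$ is a group.
\end{lemma}
\begin{proof}
Let $\Omega$ be a bounded pseudoconvex neighborhood of $Z$ and let $\cQ = L^2_a(\Omega)'$. We first find an inverse of $[\cQ]$. Let $S$ be the unilateral shift on $\ell^2$, and choose $r$ with $|\lambda_i| < r$ for all $\lambda \in \overline{\Omega}$ and all $i$. Let $A$ be the tuple on $(\ell^2)^{\otimes n}$ where $A_1$ acts as $rS$ on the first factor and $A_i$ acts as $rS^*$ on the $i$-th factor for $i \geq 2$.

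The complex $\Kos(A - \lambda)$ is the tensor product of $n$ complexes of length one. The first maps to $\cc$ in degree $0$ by $\xi \mapsto \sum_k \xi_k (\lambda_1/r)^k$. Each of the others maps to $\cc$ in degree $-1$ by $\xi \mapsto \xi_0$. These maps are quasi-isomorphisms of Hilbert space complexes, and hence homotopy equivalences. Their tensor product is a reduction of $A$ which consists of $\cc$ in degree $1 - n$. Theorem \ref{t:stable}(2) gives $[A] + [\cQ] = 0$.

Since $[\cQ_e] + [\cQ_{1-e}]$ is a multiple of $[\cQ]$, every class $[\cQ_e]$ is invertible. By Proposition \ref{p:red} and Theorem \ref{t:stable}(2), every element of $M(X)$ is a summand of an invertible element, and is therefore invertible.
\end{proof}

\begin{proof}[Proof of Theorem B]
The index is a group homomorphism $M(X) \to K^0(X \times Z)$. It is surjective by Lemma \ref{l:index} and Proposition \ref{p:oka}.

Suppose that $\Ind(A) = 0$. Choose a reduction of $A$, and let $e$ and $e'$ be the direct sums of its idempotents of even and odd degree. Then $[e] = [e']$ by \eqref{eq:indred}. By Proposition \ref{p:oka} there is a homotopy of holomorphic idempotents between $e \oplus 1_k$ and $e' \oplus 1_k$, up to zero blocks, over some neighborhood $U$ of $Z$. We may assume that the reduction is defined over $U$.

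Now choose a bounded pseudoconvex neighborhood $\Omega$ of $Z$ with $\overline{\Omega} \subseteq U$. The homotopy defines a $Z$-Fredholm family over $X \times [0,1]$ by Lemma \ref{l:index}. Hence
\[
[\cQ_e] + k[\cQ] = [\cQ_{e'}] + k[\cQ].
\]
As $M(X)$ is a group, $[\cQ_e] = [\cQ_{e'}]$, and Theorem \ref{t:stable}(2) gives $[A] = 0$. Together with \eqref{eq:unstable}, this proves that $\Ind : [X,\cF_Z] \to K^0(X \times Z)$ is bijective.

By the Atiyah--J\"anich theorem, $[X,C(Z,\Fred)] = K^0(X \times Z)$. Thus $D$ is bijective on path components and on free homotopy classes of maps from spheres. A based map from a sphere which is freely null-homotopic is trivial, so $D$ is injective on all homotopy groups. The target is a group-like $H$-space, so based and free homotopy classes agree in each of its components. Hence $D$ is also surjective on homotopy groups.
\end{proof}

\begin{proof}[Proof of Theorem C]
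Apply Theorem B to $Z = \{0\}$.
\end{proof}

Theorem C provides normal forms. Let $(S_1,\ldots,S_n)$ be the coordinate shifts on the Hardy space of the polydisc. This tuple has index $1$, and $(S_1^*,S_2,\ldots,S_n)$ has index $-1$. A commuting Fredholm tuple of index $k$ can thus be deformed to $k$ copies of the first tuple if $k > 0$, to $|k|$ copies of the second if $k < 0$, and to $(1,0,\ldots,0)$ if $k = 0$.

\section{Determinant line bundles}\label{s:det}
\emph{In this section $X$ is a point.}

For a commuting tuple $A$ and $\lambda \notin \sigma_e(A)$, the determinant line of $\Kos(A - \lambda)$ is $\det(H^{\ev}) \otimes \det(H^{\odd})^*$. These lines form a holomorphic line bundle $\det(A)$, see \cite[Section 7]{KN19}.

Let $V$ be a reduction of $A$ over $U$. Its mapping cone is exact. The analyticity of the torsion isomorphisms, \cite[Section 9]{KN19}, therefore identifies $\det(A)|_U$ with the alternating tensor product of the line bundles $\det(V^j)$. By Proposition \ref{p:red} and \eqref{eq:indred}, we have
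\begin{equation}\label{eq:chern}
c_1(\det(A)) = c_1(\Ind(A))
\end{equation}
on any Stein compact set which avoids $\sigma_e(A)$ and has connected complement. Cohomology groups of compact sets are \v{C}ech cohomology groups.

\begin{proof}[Proof of Theorem D]
The set $Z$ has a basis of pseudoconvex neighborhoods $U$ with the homotopy type of finite complexes of dimension at most $n$. They are obtained as sublevel sets of strictly plurisubharmonic Morse functions, \cite{AF}. For $n \leq 3$, the rank and the first Chern class give an isomorphism $K^0(U) \cong H^0(U,\zz) \oplus H^2(U,\zz)$. Passing to the limit,
\[
K^0(Z) \cong H^0(Z,\zz) \oplus H^2(Z,\zz).
\]
On a pseudoconvex open set, $c_1$ is a bijection from isomorphism classes of holomorphic line bundles to $H^2(U,\zz)$. The result now follows from Theorem B and \eqref{eq:chern}.
\end{proof}

\begin{example}
For $Z = \TT^2 \subseteq \cc^2$, the components of $\cF_Z$ are labelled by two integers: the index, and the degree of $\det(A)$ on the torus. In particular, there are commuting pairs which have index zero at every point of $\TT^2$ but cannot be deformed, within $\cF_Z$, to a pair whose spectrum avoids $\TT^2$. For $Z = \TT^4 \subseteq \cc^4$, the map from $K^0(Z)$ given by the rank and the first Chern class has a non-zero kernel. So the conclusion of Theorem D fails for $n = 4$.
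\end{example}

Connectedness of the complement is needed already for $n = 1$. If $Z$ is the unit circle, the Riesz projection shows that the scalars $0$ and $2$ lie in different components of $\cG_Z$. We end by showing that the Stein condition is needed in Theorem B.

\begin{example}\label{e:nonstein}
Write $z_j = e^{y_j + i\theta_j}$, and let
\[
Z := \{ (z_1,z_2,z_3,0) \in \cc^4 \mid y_1^2 + y_2^2 + y_3^2 = 1 \} \cong S^2 \times \TT^3.
\]
This submanifold has codimension three, so its complement is connected. Let $\Sigma \subseteq Z$ be the sphere given by $\theta = 0$. It lies in $\rr^4$ and is therefore Stein.

Let $A \in \cF_Z$, and restrict $\det(A)$ to a connected $\TT^3$-invariant neighborhood of $Z$ in $\cc^3 \times \{0\}$. Since this line bundle is holomorphic, its first Chern class is represented by a closed $(1,1)$-form. Averaging over $\TT^3$, we may take this form to be
\[
\omega = \sum_{j,k} h_{jk}(y)\, (dy_j + i\,d\theta_j) \wedge (dy_k - i\,d\theta_k).
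\]
For $j < k$, the terms $dy_j \wedge dy_k$ and $d\theta_j \wedge d\theta_k$ have the same coefficient $h_{jk} - h_{kj}$. The equation $d\omega = 0$ forces the coefficient of $d\theta_j \wedge d\theta_k$ to be constant. So $\omega|_\Sigma$ is the restriction of a constant $2$-form on $\rr^3$, and its integral vanishes.

By \eqref{eq:chern}, the first Chern class of $\Ind(A)$ vanishes on $\Sigma$. The pullback of the Hopf bundle along $Z \to S^2$ is therefore not the index of any commuting tuple.
\end{example}

\end{document}
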